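\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title{$p$-spectra, length spectra and local geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58J53; Secondary 53C22, 53C27, 53C55}
\keywords{Hodge Laplacian, isospectral, complex length spectrum, Dirac operator, torus bundle, flat manifold}

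\begin{document}

\begin{abstract}
In every dimension $n\ge5$ we construct metrics on a simply connected closed manifold (on $S^2\times S^3$ when $n=5$) that are $p$-isospectral for every $p$, have the same complex length spectrum and the same Dirac spectrum, and yet have no isometric open subsets. The proof rests on a unitary operator, available on every polarized K\"ahler manifold, that acts on forms as an antiholomorphic isometry would.

By a second construction, every compact flat manifold of dimension $n\ge2$ with positive first Betti number carries, arbitrarily near its flat metric, arbitrarily large families of metrics that are $p$-isospectral for every $p$ and have pairwise nonisometric universal covers. In particular the $2$-torus and the Klein bottle carry isospectral nonisometric metrics, and the number of mutually isospectral metrics on a closed surface cannot be bounded in terms of its topology.
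\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed connected Riemannian $n$-manifold. The eigenvalues of $dd^*+d^*d$ on $p$-forms, each repeated according to its multiplicity, make up the \emph{$p$-spectrum} of $M$. Manifolds with equal $p$-spectra are \emph{$p$-isospectral}. We say \emph{isospectral} when $p=0$, and \emph{Hodge isospectral} when the equality holds for all $p$.

By a closed geodesic we mean a unit speed geodesic $c:\R\to M$ together with a period $l>0$. Parallel transport over one period determines a conjugacy class $[V]$ in $O(n-1)$, and $(l,[V])$ is the \emph{complex length} of $c$. The multiplicity of a complex length is the number of connected components of the space of closed geodesics having it. For flat manifolds this is the number of free homotopy classes, as in \cite[Prop.~2.1]{MR}. The complex lengths with their multiplicities form the \emph{complex length spectrum}.

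Miatello and Rossetti \cite{MR} compared these invariants on compact flat manifolds and found that few of them determine one another. They also gave nonisometric flat manifolds on which all of them agree. Such manifolds have the same universal cover, and so do the Hodge isospectral manifolds obtained by the methods of \cite{Mi,Vi,Su,DG}. For the spectrum on functions much more is known. Gordon \cite{Go} and Szab\'o \cite{Sz} found isospectral manifolds with different local geometry, and Schueth \cite{Sc1} found simply connected ones; see also \cite{Sc2,Sc3,AYY}. The forms, however, carry more local information. The $1$-spectrum in general distinguishes the metrics of \cite{Sc1}, and the $p$-spectra for $p\le2$ detect constant curvature and the Einstein condition \cite{Pa}. This leads to the question whether all the $p$-spectra, if necessary together with the complex length spectrum, determine the local geometry of $M$, or its universal cover. We know of no counterexample in the literature.

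Our first goal is to show that the local geometry is not determined, already in dimension five. For each $n\ge5$ we give $2^{\lfloor (n-3)/2\rfloor}$ metrics of positive Ricci curvature on a simply connected closed $n$-manifold that are Hodge isospectral, have the same complex length spectrum and the same Dirac spectrum, and such that no open set of one is isometric to an open set of another (Theorem~\ref{main}). The manifold is $S^2\times S^3$ for $n=5$ and $S^3\times S^3$ for $n=6$.

The examples are torus bundles over products of K\"ahler manifolds, and one passes from one to another by changing the sign of the curvature over a single factor. If that factor has an antiholomorphic isometry, the local geometry does not change. The main point is that on forms a substitute for such an isometry always exists (Proposition~\ref{U}). The comparison of torus bundles one weight at a time is due to Gordon \cite{Go}; a partial change of sign occurs, for groups of Heisenberg type, in \cite{Sz}; and isospectral line bundles over K\"ahler manifolds are studied in \cite{GKSW}. The K\"ahler identities have been used before to split the Hodge Laplacian into finite blocks, for instance in \cite{MPR,Sm}.

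Our second goal concerns all dimensions $n\ge2$. We show that near any compact flat manifold with $b_1>0$ there are Hodge isospectral families of arbitrarily large size whose universal covers are pairwise nonisometric (Theorem~\ref{flat}). The case of surfaces is of particular interest. Sunada's method gives isospectral orientable surfaces of every genus $\ge2$ (see \cite{Bu,BT,BK}), but to our knowledge no example of genus one was known, nor any pair of smooth closed isospectral surfaces with different universal covers. Moreover, the size of an isospectral family of hyperbolic surfaces is bounded in terms of the genus \cite[Ch.~13]{Bu}, whereas on the $2$-torus we find no bound at all. The tool here is the trace identities of Horowitz \cite{Ho}. Randol \cite{Ra} applied them to lengths of geodesics on hyperbolic surfaces, and we apply them to transfer matrices. For rigidity results on deformations of Liouville tori, a class that contains our $2$-tori of revolution, see \cite{HKLV}.

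The metrics of the second construction are locally isometric to one another. We do not decide whether the $p$-spectra determine the local geometry in dimensions $2$, $3$ and $4$.

The paper is organized as follows. Section~1 recalls the K\"ahler identities and introduces the torus bundles. Their $p$-spectra are compared in Section~2, and their complex length spectra and Dirac spectra in Section~3. Section~4 treats their local geometry. Section~5, which is independent of the others, contains the construction near flat metrics.

\section{Preliminaries}

By a \emph{polarized K\"ahler manifold} we mean a compact connected K\"ahler manifold $(B,g,J)$, with K\"ahler form $\omega=g(J\cdot,\cdot)$, together with a principal $\R/2\pi\Z$-bundle $P\to B$ and a connection form $\theta$ such that $d\theta=\omega$. Pullbacks by bundle projections are omitted from the notation. Any closed oriented surface of area $2\pi$ can be polarized. For the $2$-sphere, $P=S^3$ is then the Hopf bundle.

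Let $m=\dim_\C B$ and let $\xi$ generate the circle action on $P$. For $k\in\Z$ let $\Omega_k(B)$ be the space of complex forms $\alpha$ on $P$ with $\iota(\xi)\alpha=0$ and $\mathcal L_\xi\alpha=ik\alpha$. It carries the operators
\[
D\alpha=d\alpha-\theta\wedge\mathcal L_\xi\alpha,\qquad \ell\alpha=i\,\omega\wedge\alpha,\qquad\text{with } D^2=-k\ell .
\]
Thus $\Omega_k(B)$ is the space of forms on $B$ with values in a Hermitian holomorphic line bundle $E^k$ of curvature $-ik\omega$, and $D=\partial+\db$ is its Chern connection. We use the $L^2$ product over $B$. Complex conjugation maps $\Omega_k(B)$ isometrically onto $\Omega_{-k}(B)$, commutes with $D$ and anticommutes with $\ell$.

We have
\begin{equation}\label{K1}
\partial^2=\db^2=0,\qquad \partial\db+\db\partial=-k\ell,\qquad [\partial,\ell]=[\db,\ell]=0.
\end{equation}
Put $\square'=\partial\partial^*+\partial^*\partial$ and $\square''=\db\db^*+\db^*\db$. On forms of bidegree $(p,q)$, the K\"ahler identities and the Bochner--Kodaira--Nakano identity \cite[VI.5, VII.1]{De} read
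\begin{equation}\label{K2}
\begin{gathered}
{}[\partial^*,\ell]=\db,\qquad [\db^*,\ell]=-\partial,\qquad [\ell,\ell^*]=p+q-m,\\
\partial\db^*+\db^*\partial=0,\qquad \square''=\square'+k(p+q-m).
\end{gathered}
\end{equation}
The factor $i$ in $\ell$ was chosen to make all the coefficients real.

\begin{lemma}\label{blocks}
Let $Z$ be the operator equal to $\square''-kp=\square'+k(q-m)$ in bidegree $(p,q)$. Its eigenspaces in $\Omega_k(B)$ are finite dimensional, bigraded and mutually orthogonal, and they span a dense subspace. They are stable under $\partial,\db,\ell$ and their adjoints.
\end{lemma}

\begin{proof}
The operator $Z$ is elliptic and self-adjoint and preserves bidegrees, which gives the first assertion. Its first expression shows that it commutes with $\db$, and its second that it commutes with $\partial$. By \eqref{K1} and \eqref{K2}, $[\square'',\ell]=-(\db\partial+\partial\db)=k\ell$. Since $\ell$ raises $p$ by one, $[Z,\ell]=0$. Taking adjoints finishes the proof.
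\end{proof}

\begin{definition}
Let $B_1,\dots,B_r$ be polarized K\"ahler manifolds, with data $g_j,\omega_j,P_j,\theta_j$. Let $\Lambda$ be a lattice in the Euclidean space $\R^e$, let $T=\R^e/2\pi\Lambda$, and let $a=(a_1,\dots,a_r)\in\Lambda^r$. We denote by $M(a)$ the quotient of $P_1\times\dots\times P_r\times T$ by the free action of $(\R/2\pi\Z)^r$ given by
\[
(x_1,\dots,x_r,\tau)\cdot s=\Big(x_1s_1,\dots,x_rs_r,\ \tau-\sum_j s_ja_j\Big).
\]
It is a principal $T$-bundle over $B_1\times\dots\times B_r$, with connection form $\Theta=d\tau+\sum\theta_ja_j$ and curvature $d\Theta=\sum\omega_ja_j$. We give it the metric $\sum g_j+|\Theta|^2$.

For $\eps\in\{\pm1\}^r$ we write $\eps a=(\eps_1a_1,\dots,\eps_ra_r)$.
\end{definition}

The tangent bundle of $M(a)$ is the orthogonal sum of the horizontal lifts $H_j$ of the $TB_j$ and of the vertical bundle, which $\Theta$ identifies with $\R^e$. Let $X=\sum X_j$ and $Y=\sum Y_j$ be horizontal lifts of vector fields on the base, and let $u,v\in\R^e$. The Koszul formula gives
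\begin{equation}\label{LC}
\begin{gathered}
\nabla_XY=\nabla^{\rm base}_XY-\tfrac12\sum_j\omega_j(X_j,Y_j)\,a_j,\\
\nabla_Xu=\nabla_uX=\tfrac12\sum_j\la u,a_j\ra JX_j,\qquad \nabla_uv=0 .
\end{gathered}
\end{equation}

In comparing $M(a)$ with $M(\eps a)$ we may change one sign at a time. Throughout Sections 2 and 3 we therefore put $a'=(-a_1,a_2,\dots,a_r)$.

\section{$p$-spectra of torus bundles}

The complex forms on $M(a)$ decompose under $T$ into weight spaces indexed by the dual lattice $\Lambda^*$. Fix $\mu\in\Lambda^*$ and put $k_j=\la\mu,a_j\ra$. The forms
\[
\exp(i\la\mu,\tau\ra)\,\alpha_1\wedge\dots\wedge\alpha_r\wedge\beta,
\]
where $\alpha_j\in\Omega_{k_j}(B_j)$ and $\beta$ is a wedge product of components of $\Theta$, descend to $M(a)$. They identify the $L^2$ forms of weight $\mu$ with the Hilbert space completion of
\begin{equation}\label{tensor}
\Omega_{k_1}(B_1)\otimes\dots\otimes\Omega_{k_r}(B_r)\otimes{\textstyle\bigwedge}\,\C^e ,
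\end{equation}
isometrically up to a constant that depends only on $T$. Since $d\alpha_j=D\alpha_j+ik_j\theta_j\wedge\alpha_j$, the exterior derivative becomes
\begin{equation}\label{d}
d=\sum_jD_j+i\la\mu,\Theta\ra\wedge{}-i\sum_j\ell_j\,\iota(a_j).
\end{equation}
Here $D_j$ and $\ell_j$ act on the $j$-th factor, the wedge product and the contraction $\iota(a_j)$ act on the last one, and the usual signs of a graded tensor product are understood.

\begin{example}
On functions of weight $\mu$ the Laplacian is $\sum D_j^*D_j+|\mu|^2$. Passing from $a$ to $a'$ replaces $k_1$ by $-k_1$, and complex conjugation shows that the spectrum of $D_1^*D_1$ is unchanged. So $M(a)$ and $M(a')$ are isospectral. On forms this argument breaks down: the last term of \eqref{d} couples the factors, and an antilinear map on one factor cannot be tensored with the identity on the others. We need a \emph{linear} map with the properties of complex conjugation.
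\end{example}

\begin{lemma}\label{real}
Let $B$ be a polarized K\"ahler manifold and let $\cH\subset\Omega_k(B)$ be an eigenspace of $Z$. Then $\cH$ has an orthonormal basis, consisting of forms of pure bidegree, in which $\partial$, $\db$ and $\ell$ have real matrices.
\end{lemma}

\begin{proof}
Put $R=\{\partial,\db,\ell\}$. We prove the assertion for every bigraded subspace $\cH'\subset\cH$ that is stable under the elements of $R$ and their adjoints, by induction on $\dim\cH'$. Choose a unit vector $v\in\cH'$ of pure bidegree and of least possible total degree. Then $x^*v=0$ for all $x\in R$. Let $W$ be the \emph{real} span of the vectors $y_1\cdots y_sv$, with $s\ge0$ and $y_i\in R$.

We claim that $x^*y_1\cdots y_sv\in W$ for all $x\in R$, and we argue by induction on $s$. The case $s=0$ is clear. For $s>0$ put $w=y_2\cdots y_sv$. Then
\[
x^*y_1w=\pm\, y_1x^*w+Cw,
\]
where $C$ is the graded commutator of $x^*$ and $y_1$. The first term lies in $W$ by induction. By \eqref{K2} and its adjoint, $C$ is, up to sign, one of
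\[
0,\quad \partial,\quad\db,\quad\partial^*,\quad\db^*,\quad\square',\quad\square'',\quad[\ell,\ell^*].
\]
The first three preserve $W$, and the next two send $w$ into $W$ by induction. The last three multiply $w$ by a real number, because $w\in\cH$ has pure bidegree. This proves the claim.

The component of any element of $W$ in the degree of $v$ is a real multiple of $v$. Hence for $w\in W$ the number
\[
\la y_1\cdots y_sv,w\ra=\la v,y_s^*\cdots y_1^*w\ra
\]
is real, so the Hermitian product is real on $W$. Choose a real orthonormal basis of $W$ consisting of forms of pure bidegree. It is an orthonormal basis of the complex space $\C W$, and in it the elements of $R$ have real matrices. The orthogonal complement of $\C W$ in $\cH'$ is again bigraded and stable, so the induction hypothesis applies to it.
\end{proof}

\begin{proposition}\label{U}
For $\cH$ as above, there is a complex linear unitary map $U$ from $\cH$ onto $\overline{\cH}\subset\Omega_{-k}(B)$ that preserves the total degree and satisfies
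\[
UD=DU,\qquad U\ell=-\ell\,U .
\]
\end{proposition}

\begin{proof}
Take the basis $\{v_s\}$ of Lemma~\ref{real} and let $U$ be the linear map with $Uv_s=\bar v_s$. On the real span of the $v_s$, which is stable under $D$ and $\ell$, the map $U$ agrees with complex conjugation. The two identities therefore hold on this real span, and by linearity on $\cH$.
\end{proof}

\begin{theorem}\label{hodge}
For any polarized K\"ahler manifolds $B_1,\dots,B_r$, any $a\in\Lambda^r$ and any $\eps\in\{\pm1\}^r$, the manifolds $M(a)$ and $M(\eps a)$ are $p$-isospectral for all $p$.
\end{theorem}

\begin{proof}
Fix $\mu$ and choose an eigenspace $\cH_j\subset\Omega_{k_j}(B_j)$ of $Z$ for each $j$. By Lemma~\ref{blocks} and \eqref{d}, the space
\[
\mathcal V=\cH_1\otimes\cH_2\otimes\dots\otimes\cH_r\otimes{\textstyle\bigwedge}\,\C^e
\]
is a finite dimensional graded space of smooth forms on $M(a)$, stable under $d$ and $d^*$. As $\mu$ and the $\cH_j$ vary, these spaces give an orthogonal decomposition of the $L^2$ forms. So the $p$-spectrum of $M(a)$ is the union of the spectra of $dd^*+d^*d$ on their components of degree $p$.

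The same holds for $M(a')$ and the spaces
\[
\mathcal V'=\overline{\cH}_1\otimes\cH_2\otimes\dots\otimes\cH_r\otimes{\textstyle\bigwedge}\,\C^e .
\]
On $\mathcal V'$ the exterior derivative is given by \eqref{d}, with the sign of the term $\ell_1\iota(a_1)$ reversed. By Proposition~\ref{U}, the map $U\otimes1:\mathcal V\to\mathcal V'$ preserves degrees and commutes with $d$. Being unitary, it also commutes with $d^*$, and hence with the Laplacian.
\end{proof}

\section{Length spectra and Dirac spectra}

The counterpart of $U$ for geodesics consists in reversing time in one factor.

\begin{proposition}\label{length}
The manifolds $M(a)$ and $M(\eps a)$ have the same complex length spectrum.
\end{proposition}

\begin{proof}
Let $c$ be a curve in $M(a)$ with projections $b_j$ to $B_j$, and put $u=\Theta(\dot c)$ and $\kappa_j=\la u,a_j\ra$. By \eqref{LC}, a vector field along $c$ with horizontal components $w_j$ and vertical component $\eta$ is parallel if and only if
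\begin{equation}\label{par}
\nabla_tw_j+\tfrac12\kappa_jJw_j+\tfrac12\la\eta,a_j\ra J\dot b_j=0,\qquad
\dot\eta=\tfrac12\sum_j\omega_j(\dot b_j,w_j)\,a_j .
\end{equation}
In particular $c$ is a geodesic if and only if $u$ is constant and
\begin{equation}\label{geo}
\nabla_t\dot b_j=-\kappa_jJ\dot b_j\qquad(1\le j\le r).
\end{equation}
The data $(b_1,\dots,b_r,u)$ determine $c$ up to the action of $T$.

Suppose that every $b_j$ has period $l$. Lift $c$ to a curve $(x_1,\dots,x_r,\tau)$ with each $x_j$ horizontal, so that $\dot\tau=u$, and write $x_j(l)=x_j(0)s_j$. Then $c$ has period $l$ if and only if
\begin{equation}\label{close}
lu+\sum_js_ja_j\in2\pi\Lambda .
\end{equation}
Now replace $a$ by $a'$ and $b_1(t)$ by $b_1(-t)$, keeping $u$ and the other $b_j$. Both $\kappa_1$ and $s_1$ change sign, so \eqref{geo} and \eqref{close} are preserved, and so is the speed. In terms of initial conditions this is the map $\dot b_1(0)\mapsto-\dot b_1(0)$. We thus have a length preserving homeomorphism between the spaces of closed geodesics of $M(a)$ and of $M(a')$, both taken modulo $T$. Since $T$ is connected, it remains only to see that corresponding geodesics have conjugate holonomies.

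Let $W_j\subset b_j^*TB_j$ be the orthogonal complement of $\dot b_j$ and $J\dot b_j$. It is parallel along $b_j$ by \eqref{geo}. For those $j$ with $\dot b_j\neq0$ write $w_j=y_j\dot b_j+z_jJ\dot b_j+w_j^\perp$ with $w_j^\perp\in W_j$, and for the others put $w_j^\perp=w_j$. Then \eqref{par} splits into the equations $\nabla_tw_j^\perp=-\frac12\kappa_jJw_j^\perp$ and the system with constant coefficients
\[
\dot y_j=-\tfrac12\kappa_jz_j,\qquad
\dot z_j=\tfrac12\kappa_jy_j-\tfrac12\la\eta,a_j\ra,\qquad
\dot\eta=\tfrac12\sum_j|\dot b_j|^2z_ja_j .
\]
This system is written in a periodic frame, and it is unchanged when $a_1$, $\kappa_1$ and $z_1$ all change sign. The equations on $W_j$ for $j>1$ do not change either. On $W_1$ the holonomy of $c$ is $\exp(-\frac12\kappa_1lJ)\,Q$, where $Q$ is the parallel transport around $b_1$ and commutes with $J$. For the corresponding geodesic of $M(a')$ this map is replaced by its inverse. An orthogonal map has the same characteristic polynomial as its inverse. So the two holonomies have the same characteristic polynomial, and their restrictions to the normal spaces are conjugate in $O(n-1)$.
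\end{proof}

Assume now that the $B_j$ are surfaces, each with a spin structure. Since $TM(a)=\bigoplus H_j\oplus\R^e$, these induce a spin structure on $M(a)$. Recall that the Dirac spectrum is symmetric about $0$ in even dimensions, and changes sign with the orientation in odd dimensions.

\begin{proposition}\label{dirac}
If the $B_j$ are surfaces, the manifolds $M(\eps a)$, suitably oriented, all have the same Dirac spectrum.
\end{proposition}

\begin{proof}
Let $S_j$ be the spinor bundle of $B_j$, graded by $\gamma_j=i\omega_j\cdot$, where the dot is Clifford multiplication. The spinor bundle of $M(a)$ is the graded tensor product of the $S_j$ and of an irreducible Clifford module for $\R^e$. Inserting \eqref{LC} in the formula for the spin connection, one finds that on spinors of weight $\mu$ the Dirac operator is
\[
\cD=\sum_j\cD_j+i\mu\cdot{}-\tfrac14\sum_j\omega_j\cdot a_j\cdot{},
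\]
where $\cD_j$ is the Dirac operator of $S_j\otimes E^{k_j}$ (compare \cite{AB}). Separating the first factor, the Dirac operators of $M(a)$ and $M(a')$ in weight $\mu$ take the form
\[
\cD=\cD_1\otimes1+\gamma_1\otimes R+1\otimes A,\qquad
\cD'=\cD_1'\otimes1+\gamma_1\otimes R-1\otimes A .
\]
Here $\cD_1'$ is the Dirac operator of $S_1\otimes E^{-k_1}$, the term $1\otimes A$ is $-\frac14\omega_1\cdot a_1\cdot$, and $R$ collects the remaining terms.

The bundle $S_1$ has a parallel quaternionic structure that commutes with Clifford multiplication by real vectors. Combined with complex conjugation on $E^{k_1}$, it gives an antiunitary map $C$ with $C\cD_1=\cD_1'C$ and $C\gamma_1=-\gamma_1C$. There is an orthonormal basis of eigenvectors of $\gamma_1$ in which $\cD_1$ is real. Indeed, take such a basis of $\ker\cD_1$, together with the pairs $\psi,\ \lambda^{-1}\cD_1\psi$, where $\psi$ runs through an orthonormal basis of the solutions of $\gamma_1\psi=\psi$, $\cD_1^2\psi=\lambda^2\psi$, $\lambda>0$.

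Let $U$ be the linear map that agrees with $C$ on this basis. It is unitary, $U\cD_1=\cD_1'U$ and $U\gamma_1=-\gamma_1U$. Therefore
\[
(U\otimes1)\,\cD\,(U\otimes1)^{-1}=\cD_1'\otimes1-\gamma_1\otimes R+1\otimes A=-(\gamma_1\otimes1)\,\cD'\,(\gamma_1\otimes1).
\]
Thus each change of sign in $a$ multiplies the Dirac spectrum by $-1$, and the assertion follows.
\end{proof}

\section{Local geometry}

To tell the manifolds $M(\eps a)$ apart we use a surface that differs everywhere from its mirror image. Let $g_0$ be the metric of the unit sphere $S^2\subset\R^3$ and let $h=xyz+x^2+2y^2$. For $\delta>0$ let $g_\delta$ be the constant multiple of $\exp(\delta h)\,g_0$ that has area $2\pi$. Its Gauss curvature $K$ tends uniformly to $2$ as $\delta\to0$.

\begin{lemma}\label{chiral}
Every isometry between connected open subsets of $(S^2,g_\delta)$ preserves the orientation.
\end{lemma}

\begin{proof}
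In a complete, simply connected, real analytic Riemannian manifold, every isometry between connected open subsets extends to a global one \cite[Ch.~VI, Cor.~6.4]{KN}. So it is enough to consider the isometry group $G$ of $g_\delta$. It is a compact group of conformal maps of $S^2$, and hence fixes a point of the hyperbolic ball bounded by $S^2$. It contains the half-turns about the three coordinate axes, so this point is the origin and $G\subset O(3)$. Thus $G$ preserves $h$, and with it the even part $x^2+2y^2$ and the odd part $xyz$. The former makes the elements of $G$ diagonal, and the latter then forces their determinant to be $1$.
\end{proof}

\begin{theorem}\label{main}
For each $n\ge5$ there is a simply connected closed spin $n$-manifold carrying $2^{\lfloor(n-3)/2\rfloor}$ smooth metrics of positive Ricci curvature such that:
\begin{enumerate}
\item[(i)] they are $p$-isospectral for all $p$, $0\le p\le n$;
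\item[(ii)] they have the same complex length spectrum;
\item[(iii)] for suitable orientations they have the same Dirac spectrum;
\item[(iv)] no nonempty open set of one of them is isometric to an open set of another.
\end{enumerate}
The manifold is $S^2\times S^3$ if $n=5$ and $S^3\times S^3$ if $n=6$.
\end{theorem}

\begin{proof}
Write $n=2r+e$ with $r\ge2$ and $e\in\{1,2\}$. Let every $B_j$ be $(S^2,g_\delta)$, let $\Lambda=\rho\,\Z^e$, and put
\[
a_j=\rho j\quad(e=1),\qquad\qquad a_j=\rho\,(1,j-1)\quad(e=2).
\]
The $a_j$ generate $\Lambda$, their lengths are distinct, and $\la a_1,a_j\ra\ne0$ for all $j$. Fix $\rho>0$ with $\sum|a_j|^2<1$; the number $\delta$ will be chosen below. We consider the $2^{r-1}$ manifolds $M(\eps a)$ with $\eps_1=1$.

Complex conjugation on $P_j=S^3\subset\C^2$ inverts the circle action, so all these manifolds are diffeomorphic. In the homotopy sequence of $M(a)$, the boundary map $\Z^r\to\pi_1(T)\cong\Lambda$ sends the $j$-th generator to $\pm a_j$. It is onto, so $M(a)$ is simply connected. If $n=6$, then $a_1,a_2$ is a basis of $\Lambda$ and $M(a)\cong P_1\times P_2$. If $n=5$, then $a_1$ generates $\Lambda$, and $M(a)$ is a linear bundle over $B_2$ with fibre $P_1=S^3$. Its clutching loop is a square in $\pi_1(SO(4))=\Z_2$, so the bundle is trivial.

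Assertions (i), (ii) and (iii) follow from Theorem~\ref{hodge} and Propositions~\ref{length} and~\ref{dirac}.

The fibres of $M(\eps a)$ are flat and totally geodesic, and the forms $\omega_j$ are parallel on the base. So \eqref{LC}, or \cite[9.36]{Be}, shows that the Ricci endomorphism preserves each $H_j$ and the vertical bundle, and that
\[
\Ric|_{H_j}=K_j-\tfrac12|a_j|^2,\qquad \Ric(u,u)=\tfrac12\sum_j\la u,a_j\ra^2\quad(u\in\R^e),
\]
where $K_j$ is the Gauss curvature of $B_j$. The vertical eigenvalues lie in $(0,\frac12)$. Choose $\delta$ so small that the ranges of the functions $K_j-\frac12|a_j|^2$ are pairwise disjoint and lie in $(1,3)$. Then the Ricci curvature is positive. None of these ranges depends on $\eps$.

To prove (iv), let $\Phi$ be an isometry from a connected open subset of $M(\eps a)$ onto an open subset of $M(\eps'a)$. It preserves the Ricci tensor, so it preserves the vertical bundle and each $H_j$. In particular it preserves $H_j^\perp$, the tangent bundle to the fibres of the Riemannian submersion onto $B_j$. After shrinking its domain, $\Phi$ therefore induces an isometry between open subsets of $B_j$. By Lemma~\ref{chiral}, $\Phi^*\omega_j=\omega_j$ for each $j$.

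For sections $X,Y$ of $H_j$ in $M(\eps a)$, the vertical part of $[X,Y]$ is $-\omega_j(X,Y)\,\eps_ja_j$, and similarly in $M(\eps'a)$. Hence $d\Phi$ sends the vertical vector $\eps_ja_j$ to $\eps_j'a_j$. Since it preserves scalar products,
\[
\eps_1\eps_j\la a_1,a_j\ra=\eps_1'\eps_j'\la a_1,a_j\ra\qquad(1\le j\le r).
\]
As $\eps_1=\eps_1'=1$ and $\la a_1,a_j\ra\neq0$, we conclude that $\eps=\eps'$.
\end{proof}

\begin{remark}
For $n=5$ the two metrics are those of the circle bundles over $(S^2,g_\delta)\times(S^2,g_\delta)$ with curvature $\omega_1+2\omega_2$ and $\omega_1-2\omega_2$, and with fibres of length $2\pi\rho$. The particular metric $g_\delta$ plays no role in (i)--(iii), which hold for arbitrary metrics of area $2\pi$ on the two spheres.
\end{remark}

\section{Isospectral metrics near flat manifolds}

In this section the reversal is applied to words. A \emph{word} is a finite sequence of the letters $\mathsf A$ and $\mathsf B$, and $\tilde w$ is the word $w$ read backwards. We use Fricke's lemma (see \cite{Ho}): for each word $w$ and for $X,Y\in SL_2(\R)$, the trace of the product $w(X,Y)$ is a polynomial in $\tr X$, $\tr Y$ and $\tr XY$ that depends only on $w$. These three traces are the same for the pair $(X^t,Y^t)$, and $w(X^t,Y^t)=\tilde w(X,Y)^t$. Hence
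\begin{equation}\label{rev}
\tr\tilde w(X,Y)=\tr w(X,Y).
\end{equation}

Horowitz \cite{Ho} showed that arbitrarily many nonconjugate elements of a free group can have the same trace. We need a version without inverses. Let $\phi_+$ be the substitution
\[
\mathsf A\mapsto \mathsf u=\mathsf{AB\,AB^2AB^3},\qquad \mathsf B\mapsto \mathsf v=\mathsf{AB\,AB^2AB^4},
\]
and let $\phi_-$ be the substitution $\mathsf A\mapsto\tilde{\mathsf u}$, $\mathsf B\mapsto\tilde{\mathsf v}$. For $\eps\in\{\pm\}^N$ put $w_\eps=\phi_{\eps_1}\circ\dots\circ\phi_{\eps_N}(\mathsf A)$.

\begin{lemma}\label{words}
The $2^N$ words $w_\eps$ contain each letter equally often, and $\tr w_\eps(X,Y)$ does not depend on $\eps$. The two-sided periodic sequence $\cdots w_\eps w_\eps\cdots$, taken up to shift, determines $\eps$.
\end{lemma}

\begin{proof}
The first assertion is clear. For the others we use induction on $N$, writing $\eps=(\eps_1,\eps')$.

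We have $w_\eps(X,Y)=w_{\eps'}(X_1,Y_1)$, where $(X_1,Y_1)$ is the value at $(X,Y)$ of $(\mathsf u,\mathsf v)$ or of $(\tilde{\mathsf u},\tilde{\mathsf v})$, according to $\eps_1$. Since $\tilde{\mathsf u}\tilde{\mathsf v}$ is the reverse of $\mathsf{vu}$, formula \eqref{rev} shows that $\tr X_1$, $\tr Y_1$ and $\tr X_1Y_1$ are the same in both cases. By Fricke's lemma the trace does not depend on $\eps_1$, and by induction it does not depend on $\eps'$.

In the periodic sequence of $w_\eps$, the lengths of the successive runs of $\mathsf B$'s read $\dots,1,2,*,1,2,*,\dots$ if $\eps_1=+$, and $\dots,*,2,1,*,2,1,\dots$ if $\eps_1=-$, where each $*$ is $3$ or $4$. This determines $\eps_1$. Reading $3$ as $\mathsf A$ and $4$ as $\mathsf B$, we recover the periodic sequence of $w_{\eps'}$.
\end{proof}

Fix $N$ and $l>0$, and let $l_0$ be $l$ divided by the number of letters of $w_\eps$. Choose a smooth function $\beta\ge0$ with compact support in $(0,l_0)$, such that $\{\beta>0\}$ is a nonempty interval and $\beta$ is not symmetric about its midpoint. For $\delta>0$ let $f_\eps$ be the smooth function of period $l$ obtained by spelling $w_\eps$ on consecutive intervals of length $l_0$, with $1+\delta\beta$ for each $\mathsf A$ and $1+2\delta\beta$ for each $\mathsf B$.

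\begin{lemma}\label{ode}
Let $s\in\R$, $\nu\ge0$ and $\zeta\in\C$ with $|\zeta|=1$. For $f=f_\eps$, the eigenvalues $\lambda$ of
\begin{equation}\label{SL}
-(f^su')'+\nu f^{s-2}u=\lambda f^su,\qquad u(t+l)=\zeta u(t),
\end{equation}
counted with multiplicities, do not depend on $\eps$.
\end{lemma}

\begin{proof}
Fix $\lambda\in\R$. Let $X,Y\in SL_2(\R)$ be the matrices that transport the Cauchy data $(u,f^su')$ across an interval of type $\mathsf A$ and of type $\mathsf B$. The multiplicity of $\lambda$ is $\dim\ker(\tilde w_\eps(X,Y)-\zeta)$. If $\zeta\ne\pm1$, it is $1$ when $\tr\tilde w_\eps(X,Y)=\zeta+\bar\zeta$ and $0$ otherwise, so the assertion follows from \eqref{rev} and Lemma~\ref{words}. By the min-max principle, the $j$-th eigenvalue of \eqref{SL} is a continuous function of $\zeta$. This settles the cases $\zeta=\pm1$.
\end{proof}

Let $F$ be a closed Riemannian manifold of dimension $n-1$ and let $\sigma$ be an isometry of $F$. We denote by $M_\sigma$ the quotient of $\R\times F$ by $(t,x)\mapsto(t+l,\sigma^{-1}x)$.

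\begin{proposition}\label{warp}
The $2^N$ metrics $g_\eps=dt^2+f_\eps(t)^2g_F$ on $M_\sigma$ are $p$-isospectral for all $p$.
\end{proposition}

\begin{proof}
Choose an orthonormal basis of the coclosed complex forms on $F$ that consists of homogeneous common eigenforms of the Laplacian and of $\sigma^*$. Let $\alpha$ be one of them, of degree $q$, with $\Delta\alpha=\nu\alpha$ and $\sigma^*\alpha=\zeta\alpha$. Let $C_\alpha$ be the space of forms
\[
u\,\alpha+v\,dt\wedge\alpha+w\,d\alpha+z\,dt\wedge d\alpha ,
\]
where $u,v,w,z$ are functions of $t$ that are multiplied by $\zeta$ under $t\mapsto t+l$. If $\nu=0$ the last two terms are absent. The spaces $C_\alpha$ are mutually orthogonal, span a dense subspace of the forms on $M_\sigma$, and are stable under $d$:
\[
d(u\alpha)=u'dt\wedge\alpha+u\,d\alpha,\qquad d(v\,dt\wedge\alpha+w\,d\alpha)=(w'-v)\,dt\wedge d\alpha .
\]
Hence they are also stable under $d^*$.

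Put $f=f_\eps$ and $s=n-1-2q$. The squared norms of the four terms are the integrals over $[0,l]$ of
\[
f^s|u|^2,\qquad f^s|v|^2,\qquad \nu f^{s-2}|w|^2,\qquad \nu f^{s-2}|z|^2 .
\]
It follows that the eigenvalue problem on $C_\alpha$ in degree $q$ is \eqref{SL}. In degree $q+2$, putting $y=f^{s-2}z$, we find
\[
d^*(z\,dt\wedge d\alpha)=-\nu f^{-s}y\;dt\wedge\alpha-f^{2-s}y'\,d\alpha .
\]
So the eigenvalue problem there is \eqref{SL} for $y$, with $2-s$ in place of $s$. The nonzero spectrum in degree $q+1$ is the union of the nonzero spectra in degrees $q$ and $q+2$. By Lemma~\ref{ode}, the nonzero part of each $p$-spectrum is independent of $\eps$. The multiplicity of the eigenvalue $0$ is a Betti number of $M_\sigma$.
\end{proof}

\begin{theorem}\label{flat}
Let $(M,g)$ be a compact flat manifold of dimension $n\ge2$ with $b_1(M)>0$, and let $N\ge1$. Every $C^\infty$-neighborhood of $g$ contains $2^N$ metrics that are $p$-isospectral for all $p$ and whose universal covers are pairwise nonisometric.
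\end{theorem}

\begin{proof}
The harmonic form representing a primitive class of $H^1(M,\Z)$ is parallel. It defines a fibration of $M$ over a circle with connected totally geodesic fibres, and the flow of its dual vector field consists of isometries. So $(M,g)$ is of the form $(M_\sigma,dt^2+g_F)$, with $F$ flat. The metrics $g_\eps$ are Hodge isospectral by Proposition~\ref{warp}, and they tend to $g$ as $\delta\to0$.

The universal cover of $g_\eps$ is $\R\times\R^{n-1}$ with the metric $dt^2+f^2|dx|^2$, where $f=f_\eps$. The $t$-lines are geodesics, and
\[
\operatorname{scal}=-\frac{4(n-1)}n\,\frac{(f^{n/2})''}{f^{n/2}},\qquad \Ric(\partial_t,\partial_t)=-(n-1)\frac{f''}f .
\]
The scalar curvature vanishes on some interval. It does not vanish identically, because $f$ is periodic and nonconstant. So there is a point where its gradient is a nonzero multiple of $\partial_t$.

An isometry onto the universal cover of $g_{\eps'}$ must send $\partial_t$ to $\pm\partial_t$ at this point. It therefore maps the $t$-line through the point onto a $t$-line, by $t\mapsto\pm t+t_0$. Put $f_1(t)=f_{\eps'}(\pm t+t_0)$. Comparing Ricci curvatures gives $f_1''/f_1=f''/f$, so $(f_1/f)'$ is a constant multiple of $f^{-2}$. Since $f_1/f$ is bounded, it is constant. Since both functions have minimum $1$, we get $f_1=f$.

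The map $t\mapsto\pm t+t_0$ thus sends the components of $\{f_\eps>1\}$ onto those of $\{f_{\eps'}>1\}$. As $\beta$ is not symmetric, the sign is $+$, and then $t_0\in l_0\Z$. So the periodic sequences of $w_\eps$ and $w_{\eps'}$ differ by a shift, and $\eps=\eps'$ by Lemma~\ref{words}.
\end{proof}

\begin{corollary}
For every $N$, the $2$-torus and the Klein bottle each carry $2^N$ mutually isospectral smooth metrics, no two of which have a common Riemannian cover.
\end{corollary}

\begin{remark}
Kuwabara \cite{Ku} proved that a metric which is $C^\infty$-close to a flat metric and isospectral to it is itself flat. Theorem~\ref{flat} shows that when $b_1>0$ this rigidity does not spread to the nearby metrics. On no neighborhood of the flat metric is the number of isometry classes with given $p$-spectra bounded.
\end{remark}

\end{document}
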